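\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem*{kt}{Threshold for property (T)}
\newtheorem*{sgt}{Spectral gap theorem}
\newtheorem*{sept}{Separation theorem}
\numberwithin{equation}{section}

\newcommand{\expect}{\mathbb{E}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Xt}{\widetilde{X}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Cdim}{Confdim}
\DeclareMathOperator{\out}{out}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Sharp thresholds for fixed points on $L^q$]{Sharp thresholds for $L^q$ fixed points and $\ell^q$-cohomology of random flag complexes}
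\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be the fundamental group of the random flag complex $X(n,p)$, where $np^2/\log n\to\infty$ and $\log (np^2)=o(\sqrt{\log n})$. We find the sharp threshold for $\Gamma$ to have the fixed point property for $L^q$-spaces, and the sharp threshold for its first $\ell^q$-cohomology to vanish. The two thresholds are different. It follows that the critical exponent for fixed points is $\log_2(np^2)+\frac12+o(1)$, while the conformal dimension of $\partial\Gamma$ is $\log_2(np^2)+1+o(1)$. It has been asked whether these two invariants agree for hyperbolic groups with property~(T). In this model they typically differ by one half.
\end{abstract}

\maketitle

\section{Introduction}

Let $G(n,p)$ be the random graph on $n$ labelled vertices whose edges are present independently with probability $p=p(n)$. Its flag complex $X(n,p)$ has a simplex for each clique. An event holds \emph{with high probability (w.h.p.)} if its probability tends to $1$ as $n\to\infty$, and all asymptotic notation refers to this limit. A threshold is \emph{sharp} if changing $p$ by a factor $1\pm\epsilon$ moves the probability from $o(1)$ to $1-o(1)$.

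Kahle used Garland's method to find where the fundamental group acquires Kazhdan's property~(T).

\begin{kt}[Kahle \cite{Kahle}]
Fix $\epsilon>0$ and let $X\sim X(n,p)$.
\begin{enumerate}
\item If $np^2\ge(\frac32+\epsilon)\log n$, then w.h.p.\ $\pi_1(X)$ has property (T).
\item If $np\ge1+\epsilon$ and $np^2\le(\frac32-\epsilon)\log n$, then w.h.p.\ it does not.
\end{enumerate}
\end{kt}

The obstruction in (2) is an edge that lies in no triangle. Once such edges are gone, the rigidity of the group can be measured on a finer scale. A group $\Gamma$ has \emph{property $FL^q$} if each of its affine isometric actions on a real space $L^q(\Omega)$, with $\Omega$ $\sigma$-finite, has a fixed point. For $q=2$ this is property (T). Let $\wp(\Gamma)$ be the supremum of those $q$ for which $\Gamma$ has $FL^q$.

We determine the threshold for $FL^q$ in the range
\begin{equation}\label{eq:range}
\frac{np^2}{\log n}\to\infty,\qquad \log (np^2)=o\big(\sqrt{\log n}\big).
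\end{equation}

\begin{theorem}\label{thm:FL}
Fix $\epsilon>0$, assume \eqref{eq:range}, and let $X\sim X(n,p)$ and $q=q(n)>2$.
\begin{enumerate}
\item If
$$p\ge\left(\frac{(1+\epsilon)\,2^{q-1/2}}{n}\right)^{1/2},$$
then w.h.p.\ $\pi_1(X)$ has property $FL^q$.
\item If
$$p\le\left(\frac{(1-\epsilon)\,2^{q-1/2}}{n}\right)^{1/2},$$
then w.h.p.\ $\pi_1(X)$ does not have property $FL^q$.
\end{enumerate}
\end{theorem}

The usual source of actions without a fixed point is the first $\ell^q$-cohomology of the universal cover $\Xt$. This is the space $\ell^qH^1(\Xt)$ of $q$-summable real $1$-cocycles modulo coboundaries of $q$-summable functions. It is isomorphic to $H^1(\Gamma,\ell^q\Gamma)$, where $\Gamma=\pi_1(X)$. It vanishes strictly before $FL^q$ appears.

\begin{theorem}\label{thm:lq}
Fix $\epsilon>0$, assume \eqref{eq:range}, and let $X\sim X(n,p)$ and $q=q(n)>2$.
\begin{enumerate}
\item If
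$$p\ge\left(\frac{(1+\epsilon)\,2^{q-1}}{n}\right)^{1/2},$$
then w.h.p.\ $\ell^qH^1(\Xt)=0$.
\item If
$$p\le\left(\frac{(1-\epsilon)\,2^{q-1}}{n}\right)^{1/2},$$
then w.h.p.\ $\ell^qH^1(\Xt)\ne0$.
\end{enumerate}
\end{theorem}

All four conclusions hold on a single event of probability $1-o(1)$, simultaneously for all $q$. In the range \eqref{eq:range} the group is w.h.p.\ hyperbolic, so its boundary has an (Ahlfors regular) conformal dimension. The proofs compute it.

\begin{corollary}\label{cor:main}
Assume \eqref{eq:range}, and let $\Gamma=\pi_1(X)$ with $X\sim X(n,p)$. Then w.h.p.\ $\Gamma$ is an infinite hyperbolic group with property (T), and
$$\wp(\Gamma)=\log_2(np^2)+\tfrac12+o(1),\qquad \Cdim(\partial\Gamma)=\log_2(np^2)+1+o(1).$$
\end{corollary}

Gromov posed the problem of evaluating such invariants for random groups \cite[9.B(g)]{Gromov}. Dru\c{t}u and Mackay \cite{DM}, following Bourdon \cite{Bou12} and Chatterji, Dru\c{t}u and Haglund \cite{CDH}, ask whether $\wp(\Gamma)=\Cdim(\partial\Gamma)$ for hyperbolic groups with property (T), and they study random groups as a test case. Corollary \ref{cor:main} gives a negative answer for almost every group in our model, and finds the size of the gap.

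The same results hold for the Linial--Meshulam complex $Y_2(n,p)$, with $np$ in place of $np^2$; see Section \ref{sec:comments}.

\subsection{Earlier work}

Hyperbolicity of $\pi_1(X)$ is due to Babson \cite{Babson}, after work of Babson, Hoffman and Kahle on $Y_2(n,p)$ \cite{BHK}. We use it in a uniform form.

\begin{theorem}[Costa--Farber--Horak {\cite[Section 4]{CFH}}]\label{thm:iso}
For each $\gamma>0$ there is a constant $C$ with the following property. If $p=o(n^{-1/3-\gamma})$, then w.h.p.\ every null-homotopic loop of length $k$ in $X(n,p)$ has a filling with at most $Ck$ triangles.
\end{theorem}

A non-elementary hyperbolic group has nonzero $\ell^qH^1$ for every $q>\Cdim(\partial\Gamma)$, by Bourdon and Pajot \cite{BP}. Hence $\wp(\Gamma)\le\Cdim(\partial\Gamma)$. For random groups both invariants have been estimated up to constant factors.

\begin{theorem}[Dru\c{t}u--Mackay \cite{DM}, Oppenheim \cite{Opp1}]
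Let $\Gamma$ be a random triangular group with $m$ generators, at a fixed density in $(1/3,1/2)$. There are constants $c,C>0$ such that w.h.p.
$$c\log m\le\wp(\Gamma)\le\Cdim(\partial\Gamma)\le C\log m.$$
\end{theorem}

Earlier lower bounds appear in \cite{Nowak,DM,LS}. For Gromov's density model see \cite{Mackay,Frost,Opp2}. The closest precedents for the precision of Corollary \ref{cor:main} are Bourdon's formula for right-angled Fuchsian buildings \cite{Bou97}, and Mackay's theorem that a random group with $l^K$ relators of length $l$ has conformal dimension $2+K+o(1)$ \cite{Mackay}. Those groups do not have property (T).

\medskip

Our vanishing proofs start from the averaging identity behind the work of Garland \cite{Garland}, Ballmann and \'Swi\k{a}tkowski \cite{BS} and \.Zuk \cite{Zuk}, which is also used in the Banach space criteria of \cite{Bou12,LS,Opp1}. We use the spectral gap to show that a cocycle is concentrated on a very sparse part of each link. The constants then come from counting.

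The count can be described informally. If a cocycle equals $1$ on an edge, then in each of the $d\approx np^2$ triangles at that edge it splits as $a+b=1$. In $\ell^q(\Xt)$, a short side can essentially serve only one long side. So splitting multiplies the $q$-energy by $d(a^q+b^q)$, whose minimum is $d\,2^{1-q}$. In a general $L^q$-space, one of the two short sides can be shared with a second long side, but the sparsity of the links forbids sharing both. The factor becomes $d(a^q/2+b^q)$, whose minimum is asymptotic to $d\,2^{1/2-q}$.

Bounding conformal dimension by means of $\ell^q$-cocycles on tree-like complexes is an idea of Bourdon and Kleiner \cite{BK}, applied to random groups in \cite{Mackay}. Our treatment of short cycles resembles the treatment of tangles in random regular graphs \cite{Friedman}.

\medskip

Section \ref{sec:prelim} contains all of the probability. The vanishing statements are proved in Section \ref{sec:van}. The non-vanishing statements and Corollary \ref{cor:main} are proved in Section \ref{sec:nonvan}. Section \ref{sec:comments} discusses what remains open.

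\section{Preliminary calculations for links and short cycles}\label{sec:prelim}

From now on $X$ denotes the $2$-skeleton of the random flag complex, and $\Gamma=\pi_1(X)$. We may assume $\epsilon<1$. Set
$$d=np^2,\qquad \eta=\epsilon/10,\qquad s=\lceil 20/\eta\rceil,\qquad L=\lfloor c_0\log n/\log d\rfloor,$$
where $c_0>0$ is a small absolute constant. By \eqref{eq:range}, $L/\log d\to\infty$.

The averaging operator $A$ of a graph replaces the value of a function at each vertex by its mean over the neighbors. Let $\lambda$ be the norm of $A$ on functions of mean zero. Here means and norms refer to the probability measure proportional to degree. We need the following case of \cite[Theorem 1.1]{HKP}.

\begin{sgt}[Hoffman--Kahle--Paquette]
If $mp/\log m\to\infty$, then with probability $1-O(m^{-10})$ the graph $G(m,p)$ is connected and has $\lambda=O((mp)^{-1/2})$.
\end{sgt}

The \emph{incidence graph} of a $2$-complex has a node for each edge and each triangle, and joins each triangle to its three edges. Let $\G$ be the incidence graph of $X$. The \emph{rank} of a connected graph is its first Betti number. A \emph{gallery} is a sequence of triangles in which consecutive ones share an edge.

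\subsection{Typical properties}

\begin{lemma}\label{lem:typical}
W.h.p.\ all of the following hold.
\begin{enumerate}
\item[(P1)] $X$ is connected, every edge lies in $(1+o(1))d$ triangles, and every vertex link has at least $d^L$ vertices.
\item[(P2)] Every link is connected and has $\lambda=O(d^{-1/2})$.
\item[(P3)] In a link with $m$ vertices, every set of $k$ vertices with $s\le k\le d^{-s}m$ spans at most $(1+\eta)k$ edges.
\item[(P4)] Every connected subgraph of $\G$ with at most $4^{30}L$ nodes has rank at most $24$.
\item[(P5)] Every loop of length $k$ in $\Xt$ bounds a van Kampen diagram with at most $C_0k$ triangles, where $C_0\ge1$ is an absolute constant.
\end{enumerate}
\end{lemma}

\begin{proof}
Chernoff bounds give (P1), and show that each link has $m=(1+o(1))\sqrt{nd}$ vertices. Given its vertex set, a link is distributed as $G(m,p)$. Since $n\le m^2$, the spectral gap theorem gives (P2). Property (P5) is Theorem \ref{thm:iso}.

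The probability that (P3) fails for a given link and a given $k$ is at most
$$\left[\frac{em}{k}(2kp)^{1+\eta}\right]^k\le\left[50d^2(k/m)^\eta\right]^k\le(k/m)^{\eta k/2}\le(s/m)^{10}.$$
Summing over $k$ and over the links gives $o(1)$.

For (P4), let $\ell=4^{30}L$. List the triangles of the subgraph so that each shares an edge with an earlier one, and build their union starting from one edge. Call a triangle \emph{fresh} if it brings a new vertex, and hence two new edges. Call the edges brought by the other triangles \emph{extra}. The expected number of ways to reach a fourth extra edge is at most
$$n^2p\sum_{k\le\ell}(k+4)^4(7\ell\, np^2)^k\big((\ell+2)^2p\big)^4=n^{-1/2}e^{O(\ell\log d)},$$
which is $o(1)$ if $c_0$ is small. So w.h.p.\ there are never more than three extra edges.

Each vertex then has at most five earlier neighbors. A triangle that is not fresh contains an extra edge at its last vertex, so there are at most $3\cdot4$ such triangles. If the union has $v$ vertices, it therefore has $f\le v+10$ triangles and $e\ge2v-3$ edges. Its incidence graph has rank $2f-e+1\le24$.
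\end{proof}

The rest of the paper is deterministic. We assume (P1)--(P5) and that $n$ is large. By (P5), the $1$-skeleton of $\Xt$ is hyperbolic with an absolute constant \cite[Chapter III.H]{BH}. By (P2), all links are connected with $\lambda<1/2$, so $\Gamma$ has property (T) \cite{BS,Zuk}.

\subsection{Exceptional cells}

\begin{lemma}\label{lem:B}
There is a set $B$ of nodes of $\G$ with the following properties.
\begin{enumerate}
\item[(B1)] Every cyclically non-backtracking closed walk of positive length at most $L$ lies in $B$.
\item[(B2)] Every non-backtracking walk of length at most $L$ with both ends in $B$ lies in $B$.
\item[(B3)] Every node has at most $48$ neighbors in $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal H$ consist of the connected subgraphs of minimum degree at least $2$ that have some rank $r\le24$ and at most $4^rL$ nodes. Let $B$ be the set of their nodes. Then (B1) is clear.

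Suppose a walk as in (B2) runs from $H_1\in\mathcal H$ to $H_2\in\mathcal H$, and let $H$ be the union of the three. It is connected and has minimum degree at least $2$. Unless $H$ equals $H_1$ or $H_2$, its rank exceeds $r=\max(\rank H_1,\rank H_2)$. It has at most $4^{r+1}L$ nodes, so its rank is at most $24$ by (P4). In either case $H\in\mathcal H$, which proves (B2).

By (B2), a node outside $B$ has at most one neighbor in $B$. Suppose a node of $B$ has $49$. As just shown, each of these $49$ incidences lies in a member of $\mathcal H$. The union of those members has minimum degree at least $2$ and a node of degree at least $49$. So its rank exceeds $24$, contrary to (P4).
\end{proof}

An edge or triangle of $X$ is \emph{exceptional} if it belongs to $B$, and \emph{ordinary} otherwise. We use the same words for their lifts to $\Xt$. By (B1), an ordinary cell lies on no cycle of length at most $L$ in the incidence graph of $\Xt$.

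Let $\lk^\circ(v)$ be the link of $v$ with the edges that come from exceptional triangles deleted. Its girth exceeds $L/2>s$. Together with (P3) this gives
\begin{equation}\label{eq:forest}
|S|\le d^{-s}|\lk(v)|\quad\Longrightarrow\quad S\text{ spans at most }(1+\eta)|S|\text{ edges of }\lk^\circ(v).
\end{equation}

\begin{lemma}\label{lem:chain}
Let $c$ be a mod $2$ chain in $\Xt$ consisting of at most $L/2$ triangles. Let $t$ be one of them, and let $e$ be an edge of $t$. If $t$ or $e$ is ordinary, then both endpoints of $e$ lie on $\partial c$.
\end{lemma}

\begin{proof}
We may assume that $e\notin\partial c$. The incidence between $t$ and $e$ lies on no cycle of the incidence graph of $c$. Delete it, and let $c'$ be the sum of the triangles in the component of $e$. Then $\partial c'$ consists of $e$ and some edges of $\partial c$. Since $\partial c'$ is a cycle, each endpoint of $e$ meets another of its edges.
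\end{proof}

Fix a vertex $o$ of $\Xt$, and write $|v|$ for the distance from $o$ to $v$.

\begin{lemma}\label{lem:level}
Every edge $vw$ of $\Xt$ lies in at most one ordinary triangle $vwy$ with $|y|\le\min(|v|,|w|)$.
\end{lemma}

\begin{proof}
We may assume that $0<|v|\le|w|$. Choose a neighbor $x$ of $v$ with $|x|=|v|-1$, and a shortest path $Q$ from $w$ to $x$ in $\lk(v)$. We show that $y$ must be the second vertex of $Q$. This is clear if $y=x$, so suppose $y\ne x$.

By hyperbolicity there is a path of length $O(1)$ from $y$ to $x$ whose vertices, apart from $y$, are all closer to $o$ than $v$ is. To get it, follow geodesics from $y$ and from $x$ toward $o$ for a distance exceeding the fellow-travelling constant, or until they reach $o$, and then cross over. Close this path up through $v$. By (P5), the resulting loop bounds a mod $2$ chain $c$ with $O(1)$ triangles. The triangles of $c$ at $v$ give a chain in $\lk(v)$ with boundary $x+y$, and so they contain a simple path $Q'$ from $y$ to $x$. In particular $Q$ and $Q'$ both have length $O(1)$.

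Suppose $y$ is not the second vertex of $Q$. Then $Q$ avoids the link edge $wy$. That edge lies on no short cycle, so $Q'$ must use it. Thus $vwy$ is a triangle of $c$, and Lemma \ref{lem:chain} puts $w$ on the loop. This contradicts $|w|\ge|v|$.
\end{proof}

\section{Vanishing cohomology and property $FL^q$}\label{sec:van}

In this section $q>2$ and $2^q\le2d$. This covers part (1) of both theorems. Let $\Gamma$ act by affine isometries on $E=L^q(\Omega)$.

\subsection{Balanced cocycles}

Write $\deg(vw)$ for the number of triangles at an edge. An equivariant map $F$ from the vertices of $\Xt$ to $E$ is \emph{balanced} if
$$\sum_{w\sim v}\deg(vw)\big(F(w)-F(v)\big)=0\quad\text{for all }v.$$

\begin{lemma}
A balanced map exists.
\end{lemma}

\begin{proof}
Since $\Gamma$ has property (T), the linear part of the action splits as $E^\Gamma\oplus E'$, where $E'$ has no almost invariant vectors \cite[Theorem A and Proposition 2.6]{BFGM}. On $E^\Gamma$ the group acts by translations, hence trivially. So we may work in $E'$.

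Let $P$ act on equivariant maps by replacing $F(v)$ with the mean of $(F(v)+F(w))/2$ over the neighbors $w$, weighted by $\deg(vw)$. Give the difference $G$ of two equivariant maps the norm $\big(\sum\deg(vw)\|G(v)\|^q\big)^{1/q}$, summed over orbits of oriented edges. The linear part of $P$ has norm at most $1$. If the norm were $1$, uniform convexity would give unit vectors $G_j$ with $G_j(v)-G_j(w)\to0$ on every edge. Their values would be almost invariant vectors. So $P$ is a strict contraction, and its fixed point is balanced.
\end{proof}

Fix a balanced $F$. For almost every $\omega\in\Omega$, the formula $\varphi(v,w)=(F(w)-F(v))(\omega)$ defines a real cocycle on $\Xt$. The function $f_v=\varphi(v,\cdot)$ on $\lk(v)$ has mean zero.

We use the following convention for sums. Suppose a nonnegative quantity is attached to each cell, or each tuple of incident cells, by a $\Gamma$-invariant Borel rule involving finitely many values of $\varphi$. Suppose it is multiplied by $|r|^q$ when $\varphi$ is multiplied by $r$. As $q\ne2$, every linear isometry of $E$ is a weighted composition operator \cite{Lamperti}. Hence the integral of the quantity over $\Omega$ depends only on the orbit of the cell. \emph{A sum over cells will mean the sum of these integrals over orbits.} Since $\Gamma$ acts freely with finitely many orbits, double counting is valid for such sums. Put
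$$\En=\sum_e|\varphi(e)|^q.$$
Our goal is to show that $\En=0$. Then $F$ is constant, and its value is a fixed point.

Let $A_v$ be the averaging operator of $\lk(v)$. Averaging the identity $\varphi(v,w)=\varphi(v,y)-\varphi(w,y)$ over the triangles $vwy$ gives
\begin{equation}\label{eq:garland}
\varphi(v,w)=A_vf_v(w)-A_wf_w(v).
\end{equation}
This holds for every cocycle, balanced or not.

\subsection{Spectral gap and concentration}

\begin{lemma}\label{lem:trunc}
Let $0<U\le\infty$ and $\Phi(x)=x^2\min(|x|,U)^{q-2}$. If $f$ has mean zero on a link, then
$$\expect\,\Phi(Af)\le14q^2\lambda^2\,\expect\,\Phi(f).$$
\end{lemma}

\begin{proof}
Let $u>0$, and put $h=f\,1_{\{|f|>(1-1/q)u\}}$ and $I=\expect h^2$. We claim that
\begin{equation}\label{eq:weak}
\expect\big[(Af)^2\,1_{\{|Af|>u\}}\big]\le5q^2\lambda^2I.
\end{equation}
If $I\ge u^2/(4q^2)$, this follows from $\expect(Af)^2\le\lambda^2\expect f^2\le\lambda^2(u^2+I)$. Otherwise $|\expect h|<u/(2q)$. Then wherever $|Af|>u$ we have
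$$|Ah-\expect h|\ge|Af|-\Big(1-\frac1q\Big)u-\frac u{2q}\ge\frac{|Af|}{2q},$$
and \eqref{eq:weak} follows from $\expect(Ah-\expect h)^2\le\lambda^2I$. Now integrate \eqref{eq:weak} against $(q-2)u^{q-3}\,du$ over $(0,U)$, and use $(1-1/q)^{2-q}\le e$.
\end{proof}

Taking $U=\infty$ and using \eqref{eq:garland} gives $\En\le O(q^22^q/d)\,\En$. This settles the case $2^q\le\sqrt d$. So from now on
$$\sqrt d\le2^q\le2d,$$
and the constant in Lemma \ref{lem:trunc} is $O(q^2)2^{-q}$.

Let $M_v=(\expect|f_v|^q)^{1/q}$. Let $\En(K)$ be the sum of $|\varphi(v,w)|^q$ over the oriented edges with $|\varphi(v,w)|\le KM_v$.

\begin{lemma}\label{lem:conc}
For each fixed $K>0$ there is $c=c(K)>0$ such that $\En(K)\le e^{-cq}\En$ for large $n$.
\end{lemma}

\begin{proof}
If $K\le1/2$, then $\En(K)\le2^{-q}\sum_v|\lk(v)|M_v^q=O(2^{-q})\En$. It remains to pass from $3K/4$ to $K$. Let $0<\theta<1/3$.

First consider the edges for which a term on the right of \eqref{eq:garland} exceeds $(1+\theta)|\varphi(v,w)|/2$ in absolute value. By Lemma \ref{lem:trunc} with $U=\infty$, they contribute at most $O(q^2)(1+\theta)^{-q}\En$.

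Every other edge counted by $\En(K)$ satisfies
$$\tfrac12(1-\theta)|\varphi(v,w)|\le|A_vf_v(w)|\le\tfrac23KM_v.$$
Apply Lemma \ref{lem:trunc} at $v$ with $U=\frac23KM_v$. Note that $\Phi(x)\le(8/9)^{q-2}|x|^q$ whenever $|x|>\frac34KM_v$. So these edges contribute at most
$$O(q^2)(1-\theta)^{-q}\Big(\En(3K/4)+(8/9)^q\En\Big).$$
If $\theta$ is small enough in terms of $c(3K/4)$, both contributions are exponentially small multiples of $\En$.
\end{proof}

Fix $K=4^{s+2}$ and $c=c(K)$. Call an edge $vw$ \emph{high} if $|\varphi(v,w)|>K\max(M_v,M_w)$, and \emph{low} otherwise. The low edges carry energy at most $e^{-cq}\En$.

Let $S_v$ be the set of $w$ for which $vw$ is high. By Markov's inequality it has measure at most $K^{-q}\le d^{-s-2}$ in $\lk(v)$. So \eqref{eq:forest} applies to the set formed by $S_v$ and its neighbors, and to all its subsets. By Hall's theorem, the subgraph of $\lk^\circ(v)$ induced on this set has an orientation with all out-degrees at most $2$. Choose one by a rule that depends only on the images of $v$ and $S_v$ in $X$.

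A \emph{pair} $(vw,t)$ consists of a high edge $vw$, its \emph{base}, and an ordinary triangle $t=vwy$. We require that $yw$ be oriented toward $w$ in $\lk^\circ(v)$, and that $yv$ be oriented toward $v$ in $\lk^\circ(w)$. The edges $vy$ and $wy$ are the \emph{sides} of the pair. By (P1) and (B3), every high edge is the base of $(1-o(1))d$ pairs. Every edge is a side of at most four pairs.

\subsection{Counting triangles}

By convexity, for $a,b\ge0$ and $r>0$,
\begin{equation}\label{eq:convex}
(a+b)^q\le(1+r)^{q-1}\big(a^q+r^{1-q}b^q\big),
\end{equation}
with equality when $b=ra$. In particular the best constant in $(a+b)^q\le\kappa(a^q+2b^q)$ is
\begin{equation}\label{eq:kappa}
\kappa=\big(1+2^{-1/(q-1)}\big)^{q-1}=(1+o(1))\,2^{q-3/2}\qquad(q\to\infty).
\end{equation}

\begin{proof}[Proof of part (1) of Theorem \ref{thm:FL}]
The sum of $|\varphi(e)|^q$ over all pairs $(e,t)$ is at least $(1-o(1))d\,\En$. We bound it from above.

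For a pair with a low side, apply \eqref{eq:convex} with $r=e^{-c}$, taking $b$ to be the absolute value of $\varphi$ on that side. These pairs contribute at most
$$4(1+r)^{q-1}\big(\En+r^{1-q}e^{-cq}\En\big)\le8(1+r)^{q-1}\En=o(d)\,\En.$$

The remaining pairs lie in ordinary triangles with three high edges. On such a triangle $|\varphi|$ takes values $a+b\ge a\ge b$, and the triangle contributes at most
$$(a+b)^q+a^q+b^q\le(\kappa+1)(a^q+2b^q).$$
Now $a^q+2b^q$ is the sum, over the three corners, of the smaller of the two values of $|\varphi|^q$ at that corner. Apply \eqref{eq:forest} to the sets $\{w\in S_v:|f_v(w)|^q>u\}$ and integrate over $u$. This shows that the corners at $v$ sum to at most $(1+\eta)\sum_w|f_v(w)|^q$. Summing over $v$, we conclude that
$$(1-o(1))\,d\,\En\le2(1+\eta)(\kappa+1)\En=(1+\eta+o(1))\,2^{q-1/2}\En.$$
Since $d\ge(1+\epsilon)2^{q-1/2}$ and $\eta<\epsilon$, this forces $\En=0$.
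\end{proof}

\begin{proof}[Proof of part (1) of Theorem \ref{thm:lq}]
Here $E=\ell^q\Gamma$, and the linear part of the action is the regular representation. Evaluating at the identity gives a single $q$-summable cocycle $\varphi$, and our sums over cells become ordinary sums over $\Xt$.

Let $T\subseteq S_v$, and let $N(T)$ be its set of neighbors in $\lk^\circ(v)$. Applying \eqref{eq:forest} to $T\cup N(T)$ and to $T$ gives
$$(1-o(1))\,d\,|T|\le(1+\eta)\big(|N(T)|+2|T|\big).$$
So $|N(T)|\ge(1-2\eta)d|T|$. By Hall's theorem, we can give each $w\in S_v$ a set of $\lfloor(1-2\eta)d\rfloor$ \emph{private} neighbors, with the sets for different $w$ disjoint.

Select a pair $(vw,vwy)$ if $y$ is private to $w$ in $\lk^\circ(v)$, private to $v$ in $\lk^\circ(w)$, and satisfies $|y|>\min(|v|,|w|)$. By (P1) and Lemma \ref{lem:level}, every high edge is the base of at least $(1-5\eta)d$ selected pairs.

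We claim that no edge $xy$ is a side of two selected pairs. By privacy, their bases could not both contain $x$ or both contain $y$. So the pairs would be $(xw,xwy)$ and $(yw',yw'x)$. The conditions on distance give $|y|\ge|x|\ge|y|$, and then $|w|,|w'|<|x|$. Lemma \ref{lem:level}, applied to $xy$, shows that $w=w'$. But then the edge $xy$ of $\lk^\circ(w)$ is oriented toward both of its ends. This proves the claim.

The two sides of a pair with base $e$ carry energy at least $2^{1-q}|\varphi(e)|^q$. Therefore
$$\En\ge(1-5\eta-o(1))\,d\,2^{1-q}\,\En.$$
Since $d\ge(1+\epsilon)2^{q-1}$ and $(1+\epsilon)(1-\epsilon/2)>1$, we get $\En=0$.
\end{proof}

\section{Non-vanishing cohomology}\label{sec:nonvan}

To prove part (2) of Theorem \ref{thm:FL}, we build a $\Gamma$-invariant measure on real cocycles, each supported on a tree-like subcomplex of $\Xt$. To prove part (2) of Theorem \ref{thm:lq}, we build $q$-summable edge lengths that keep points of the boundary apart.

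\subsection{Trees of triangles}

A \emph{tree of triangles} is a complex $Z$ obtained from disjoint triangles by gluing along edges, in such a way that the incidence graph is a tree. Its vertex links are trees. A simplicial map $\iota\colon Z\to\Xt$ is an \emph{immersion} if it is injective on each triangle and sends triangles that share an edge to different triangles.

\begin{lemma}\label{lem:embed}
Let $\iota\colon Z\to\Xt$ be an immersion of a tree of triangles whose links have diameter at most $D=o(L)$. Suppose that every edge lying in more than one triangle of $Z$ has ordinary image. Then $\iota$ is injective.
\end{lemma}

\begin{proof}
For vertices $u,u'$ of $Z$, take a shortest gallery $t_0,\dots,t_k$ with $u\in t_0$ and $u'\in t_k$. We show by induction on $k\le L/(20C_0)$ that $\iota$ preserves the distance between $u$ and $u'$. This is clear for $k=0$.

For $k\ge1$ the gallery forms a triangulated polygon $P$, whose boundary consists of two paths $\alpha,\alpha'$ from $u$ to $u'$. The edge $t_0\cap t_1$ has one endpoint $z$ on $\alpha$ and the other, $z'$, on $\alpha'$. By induction, $\iota$ identifies no two vertices of $P$, except possibly $u$ and $u'$. As $\iota$ is an immersion, it follows that $\iota(t_0)\ne\iota(t_j)$ for $j>0$.

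Let $\beta$ be a geodesic from $\iota(u)$ to $\iota(u')$. By (P5) there is a mod $2$ chain $c$ with $\partial c=\iota(\alpha)+\beta$ and at most $2C_0(k+1)$ triangles. The chain $c+\iota(P)$ has boundary $\iota(\alpha')+\beta$, and one of these two chains contains $\iota(t_0)$. By symmetry, suppose $c$ does. Lemma \ref{lem:chain} shows that $\iota(z')$ lies on $\iota(\alpha)$ or on $\beta$. It does not lie on $\iota(\alpha)$, so $\beta$ passes through it. Applying the induction hypothesis to $u,z'$ and to $z',u'$, we see that the length of $\beta$ is at least the distance from $u$ to $u'$ in $Z$. This completes the induction.

Vertices at distance $R$ in $Z$ are joined by a gallery of at most $R(D+1)$ triangles. So for any fixed $R$, geodesics of $Z$ map to $R$-local geodesics. When $R$ is large compared with the hyperbolicity constant, a nonconstant $R$-local geodesic has distinct endpoints \cite[III.H.1.13--1.14]{BH}.
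\end{proof}

\subsection{An action without a fixed point}

\begin{proof}[Proof of part (2) of Theorem \ref{thm:FL}]
Let $N$ be one more than the largest number of triangles at an edge. Choose $a,b>0$ with $a+b=1$ and $a^q+2b^q=1/\kappa$. By \eqref{eq:kappa} and the hypothesis $d\le(1-\epsilon)2^{q-1/2}$,
$$\rho:=N\big(a^q/2+b^q\big)=\frac N{2\kappa}\le1-\frac\epsilon2.$$
Let $J=\lceil6\epsilon^{-1}\log N\rceil$. Then $N^2\rho^J<1$ and $J=o(L)$.

\medskip\noindent\emph{Step 1: avoiding the exceptional cells.}
By (B2), a node of $\G$ at distance $j\in\{1,\dots,5\}$ from $B$ has one neighbor at distance $j-1$, and all its other neighbors are at distance $j+1$. Call an edge of $X$ \emph{forbidden} if its distance from $B$ is at most $1$, and \emph{allowed} otherwise. Allowed edges are ordinary. They exist, since by (B3) not every node is in $B$. Call an edge \emph{special} if its distance from $B$ is $2$ or $3$. The description of neighbors has three consequences.
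\begin{itemize}
\item A triangle with both allowed and forbidden edges has one forbidden edge and two special edges. We call it a \emph{border} triangle.
\item Every special edge lies in exactly one border triangle.
\item An allowed edge shares a non-border triangle with at most one special edge other than itself.
\end{itemize}

\medskip\noindent\emph{Step 2: types and points.}
We define \emph{types} $\tau$ generation by generation. Each has a value $u_\tau$ and a mass $m_\tau$. Generation $0$ has one type, with $u_\tau=m_\tau=1$. We pass to later generations by $J$ \emph{splitting steps}, then one \emph{tail step}, then one \emph{head step}, and we repeat this pattern forever. In a splitting step, $\tau$ has two successors $\tau a$ and $\tau b$, with
$$(u_{\tau a},m_{\tau a})=(au_\tau,\;Nm_\tau/2),\qquad(u_{\tau b},m_{\tau b})=(bu_\tau,\;Nm_\tau).$$
In a tail or head step it has one successor, of value $u_\tau$ and mass $Nm_\tau$. One period multiplies the total of $m_\tau u_\tau^q$ over a generation by $N^2\rho^J$. Hence
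\begin{equation}\label{eq:finite}
\sum_\tau m_\tau u_\tau^q<\infty.
\end{equation}

For each type $\tau$, place an interval of length $m_\tau$ over each orientation of each allowed edge, and call it the \emph{main} interval. Over oriented special edges, place also a \emph{spare} interval of the same length. A point of type $\tau$ over $(v,w)$ represents the assignment $\varphi(v,w)=u_\tau$. Its \emph{tail} is $v$ and its \emph{head} is $w$.

\medskip\noindent\emph{Step 3: tiles.}
A \emph{tile} over a triangle $t$ will be a set of two or three points over distinct edges of $t$. Their values will satisfy the cocycle identity, where an edge with no point has value $0$. We arrange that each point over an edge of $t$ belongs to exactly one tile over $t$. All matchings between intervals are made by translations.

Let $vwy$ be a border triangle, with $wy$ forbidden. For each type, match the main interval over $(v,w)$ with the spare interval over $(v,y)$, and the spare with the main. Do the same for $(w,v)$ and $(y,v)$. Two matched points form a tile.

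Triangles with three allowed edges are treated one generation at a time. Consider a point of type $\tau$ over $(v,w)$ that is not yet in a tile over $vwy$. We make it the \emph{parent} in a new tile, whose other points, its \emph{children}, are taken from main intervals of the next generation.
\begin{itemize}
\item In a tail step there is one child, over $(v,y)$.
\item In a head step there is one child, over $(y,w)$.
\item In a splitting step there is a child over each of $(v,y)$ and $(y,w)$. Their types are $\tau a,\tau b$ if the parent is in the first half of its interval, and $\tau b,\tau a$ otherwise.
\end{itemize}

We check that there is room. By Step 1, a given oriented edge receives requests from at most $N$ intervals of type $\tau$ that share its tail, and at most $N$ that share its head. In a tail or head step the total length requested is at most $Nm_\tau$, and the same is true for children of type $\tau b$. These requests are met by disjoint subintervals.

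For children of type $\tau a$, divide the main interval into $N$ slots of length $m_\tau/2$. Give distinct slots to the requests that share the tail. Then give the same slots out again, distinctly, to the requests that share the head, never giving one slot to two requests from the same triangle. In the second round each request is barred from at most two slots, and each slot from at most two requests, so Hall's theorem applies.

Thus a point of type $\tau a$ may have two parents, one at each end and in different triangles. Every other point has at most one parent.

\medskip\noindent\emph{Step 4: the cocycles.}
Lift the points and tiles to $\Xt$, and form the graph that joins each tile to its points. The universal cover of a component of this graph defines a tree of triangles $Z$ with an immersion into $\Xt$. Each edge of $Z$ either carries a point, or has value $0$ and lies in just one triangle.

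We bound the diameter of the link of a vertex $z$ of $Z$. At each corner between two edges that carry points, draw an arrow: from child to parent, from the child of type $\tau b$ to the child of type $\tau a$, or from spare point to main point. Each edge has at most one outgoing arrow at each of its ends.

Follow the arrows at $z$. The generation never increases, and it drops at least once in every three arrows. If we pass from a child made in a head step to its parent, then $z$ is the head of that parent. The parent's type was made by a tail step, and a main point of such a type has no outgoing arrow at its head. So at most one further arrow can be followed. Hence every directed path has length at most $3(J+3)$.

The edges at $z$ that carry points form a subtree of the link, and all other edges at $z$ are leaves of the link. With out-degrees at most $1$, this subtree has a unique sink. So the link has diameter at most $D=6(J+3)+2=o(L)$.

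By Lemma \ref{lem:embed}, $Z$ embeds in $\Xt$. So each component $\omega$ has at most one point over each edge, and defines a real cocycle $\varphi_\omega$ on $\Xt$, which is zero off $Z$.

Let $\Omega$ be the set of components. Each of the countably many lifted intervals injects into $\Omega$. The transition maps between them are translations on countably many measurable pieces. So Lebesgue measure defines a $\sigma$-finite measure on $\Omega$, and $\Gamma$ preserves it. By \eqref{eq:finite}, the function
$$\xi(v,w)\colon\omega\mapsto\varphi_\omega(v,w)$$
belongs to $L^q(\Omega)$. Thus $\xi$ is a nonzero equivariant cocycle on $\Xt$ with values in $L^q(\Omega)$. Since $\Xt$ is simply connected, integrating $\xi$ gives an affine isometric action of $\Gamma$.

\medskip\noindent\emph{Step 5: there is no fixed point.}
A fixed point would give $\xi(v,w)=F(w)-F(v)$, with $F$ equivariant for the linear action. Then $G=\sgn(F)|F|^{q/2}$ is an equivariant map to $L^2(\Omega)$. The real cocycle $\psi(v,w)=(G(w)-G(v))(\omega)$ vanishes exactly where $\varphi_\omega$ does.

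So $\psi(v,\cdot)$ is supported on at most $N^{D+1}=o(d^L)$ vertices of $\lk(v)$. By (P1) and the Cauchy--Schwarz inequality, its mean is $o(1)$ times its $2$-norm. With (P2), this gives $\|A_v\psi(v,\cdot)\|_2=o(1)\|\psi(v,\cdot)\|_2$. Square \eqref{eq:garland} for $\psi$, integrate over $\Omega$ and sum over orbits of edges. We find that the finite number $\sum_e|\psi(e)|^2$ is at most $o(1)$ times itself. Hence $\psi=0$ almost everywhere, which contradicts $\xi\ne0$.
\end{proof}

\subsection{Functions that separate the boundary}

Now suppose that $d\le(1-\epsilon)2^{q-1}$. Put
$$\theta=\frac12+\frac6L,\qquad\theta'=1-\frac1{12C_0}.$$
Let $\theta_t=\theta$ for an ordinary triangle $t$, and $\theta_t=\theta'$ for an exceptional one. The \emph{weight} of a gallery $t_0,\dots,t_k$ is $\prod_{i<k}\theta_{t_i}$. For a triangle $t_0$ and an edge $e$ of $\Xt$, let $W_{t_0}(e)$ be the largest weight of a gallery from $t_0$ to a triangle containing $e$. This decays exponentially with the distance from $t_0$ to $e$.

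The largest weight is attained by a gallery that enters and leaves each intermediate triangle through different edges. Summing over such galleries and using (B3), we see that $W_{t_0}$ is $q$-summable provided that
$$2\big((1+o(1))\,d\,\theta^q+48\,\theta'^{\,q}\big)<1.$$
When $d=(1-\epsilon)2^{q-1}$, we have $q\to\infty$ and $q=o(L)$, so the left side is $1-\epsilon+o(1)$. For larger $q$ it is smaller. So $W_{t_0}\in\ell^q$.

\begin{lemma}\label{lem:disc}
Let $\Delta$ be a van Kampen diagram in $\Xt$ of least area for its boundary, and let $t_0$ be a triangle of $\Delta$. Then $\sum_{e\in\partial\Delta}W_{t_0}(e)\ge1$, where edges are counted with multiplicity.
\end{lemma}

\begin{proof}
Let $T$ be a set of triangles of $\Delta$ that is connected in the dual graph. Let $\out(T)$ count their sides that are not glued to another triangle of $T$, so that $\out(T)=|T|+2-2\rank T$. We first show that
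\begin{equation}\label{eq:out}
\out(T)\ge2+\sum_{t\in T}2(1-\theta_t).
\end{equation}

Let $T_1,T_2,\dots$ be the components formed by the exceptional triangles of $T$, and let $T^\circ$ be the set of its ordinary triangles. The dual graph of $T$ is planar. The outer cycles of its bounded faces form a basis of its cycle space, of total length at most $3|T|$. So at most $6|T|/L$ of them are longer than $L/2$. Adjacent triangles of $\Delta$ have different images, by minimality. Hence each of the shorter cycles gives a cyclically non-backtracking walk in $\G$, and lies in some $T_i$ by (B1). Thus $\rank T\le\sum_i\rank T_i+6|T|/L$, which means that
$$\out(T)\ge2+|T^\circ|+\sum_i\big(\out(T_i)-2\big)-\frac{12|T|}L.$$
The outer boundary of $T_i$ has length at most $\out(T_i)$, and encloses a subdiagram of least area that contains $T_i$. Therefore $\out(T_i)\ge3$ and $|T_i|\le C_0\out(T_i)$. So $\out(T_i)-2\ge|T_i|/(3C_0)$, and \eqref{eq:out} follows.

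Let $x(t)$ be the largest weight of a gallery from $t_0$ to $t$ inside $\Delta$, or $0$ if there is none. For $0<u<1$, the set $T_u=\{t:x(t)>u\}$ is connected and contains $t_0$. A side of $t$ counted by $\out(T_u)$ either lies on $\partial\Delta$, or leads to a triangle outside $T_u$. In the second case $\theta_tx(t)\le u<x(t)$. If $t\ne t_0$, at most two sides of $t$ are of the second kind. Integrating \eqref{eq:out} for $T_u$ over $u$ gives
$$2+\sum_t2(1-\theta_t)x(t)\le\sum_{e\in\partial\Delta}W_{t_0}(e)+\sum_t2(1-\theta_t)x(t)+1.\qedhere$$
\end{proof}

\begin{lemma}\label{lem:sep}
Any two points of $\partial\Gamma$ are separated by the continuous extension of a function on the vertices of $\Xt$ whose coboundary is $q$-summable.
\end{lemma}

\begin{proof}
Let $\gamma$ be a geodesic line joining the two points, and measure distances from $o=\gamma(0)$. By exponential decay, there is an $R$ such that $\sum_{e\in\gamma}W_t(e)\le1/2$ whenever $t$ has a vertex at distance more than $R$ from $\gamma$. Let $W$ be the sum of the $W_t$ over the finitely many triangles $t$ in the ball of radius $3R+2$.

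We claim that for $j,k>3R+1$, every path $\beta$ from $\gamma(-j)$ to $\gamma(k)$ has $W$-length at least $1/2$. If $\beta$ meets the ball of radius $3R+1$, it has an edge with $W\ge1$. Otherwise, take a diagram $\Delta$ of least area between $\beta$ and $\gamma$. By Lemma \ref{lem:disc}, it suffices to find a triangle of $\Delta$ in the ball of radius $3R+2$ with a vertex more than $R$ from $\gamma$.

Suppose there is none. For each vertex within $R$ of $\gamma$, choose a nearest point $\gamma(i)$, and give the vertex the sign $+$ if $i>0$ and $-$ otherwise. Mark the edges whose ends have opposite signs. Marked edges lie in the ball of radius $3R+1$. So a triangle of $\Delta$ with a marked edge has three signed vertices, and hence exactly two marked edges. It follows that $\partial\Delta$ has an even number of marked edges. But $\gamma$ has one and $\beta$ has none. This proves the claim.

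Let $f$ be the $W$-distance from $\gamma(-j)$. Its coboundary is bounded by $W\in\ell^q$. Since $W$ decays exponentially, geodesics that stay far from $o$ have uniformly small $W$-length. So $f$ extends continuously to $\partial\Gamma$. Its value at $\gamma(\infty)$ is at least $1/2$, and its value at $\gamma(-\infty)$ is less than $1/2$ if $j$ is large.
\end{proof}

\begin{proof}[Proof of part (2) of Theorem \ref{thm:lq}]
By part (2) of Theorem \ref{thm:FL}, the group $\Gamma$ is infinite. So its boundary has at least two points. A function given by Lemma \ref{lem:sep} is not the sum of a constant and a $q$-summable function. Its coboundary is therefore nonzero in $\ell^qH^1(\Xt)$.
\end{proof}

To pass to conformal dimension we use \cite[Theorem 3.8]{BK}.

\begin{sept}[Bourdon--Kleiner]
Let $\Gamma$ be a hyperbolic group with nonempty connected boundary, acting properly and cocompactly on a connected graph. Then $\Cdim(\partial\Gamma)$ is the infimum of those $q$ for which the points of $\partial\Gamma$ are separated by continuous extensions of functions with $q$-summable coboundary.
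\end{sept}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The formula for $\wp(\Gamma)$ follows from Theorem \ref{thm:FL}, since $\epsilon$ is arbitrary. The group is infinite and has property (T), so it is one-ended and its boundary is connected. Lemma \ref{lem:sep} and the separation theorem give the upper bound on $\Cdim(\partial\Gamma)$.

If $\ell^qH^1(\Xt)=0$, then every function with $q$-summable coboundary is constant at infinity, and the same is then true for all smaller exponents. So part (1) of Theorem \ref{thm:lq} gives the lower bound.
\end{proof}

\section{Comments}\label{sec:comments}

After Lemma \ref{lem:typical}, only (P1)--(P5) were used. These also hold for the Linial--Meshulam complex $Y_2(n,p)$, which has a complete $1$-skeleton and independent triangles, when $d=np$ lies in the range that \eqref{eq:range} prescribes for $np^2$. Its links are distributed as $G(n-1,p)$, so (P1)--(P3) are proved as before. Property (P5) is in \cite{BHK}. For (P4), the expected number of ways to reach a third triangle that is not fresh is $n^{-1}e^{O(\ell\log d)}$, and with at most two such triangles the rank is at most $4$. So the two exponents for $Y_2(n,p)$ are $\log_2(np)+\frac12+o(1)$ and $\log_2(np)+1+o(1)$.

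\medskip

The range \eqref{eq:range} is a real limitation. The vanishing proofs need only $L\to\infty$, so part (1) of each theorem holds whenever $np^2/\log n\to\infty$ and $np^2=n^{o(1)}$. The constructions of Section \ref{sec:nonvan} need $L/\log d\to\infty$. We prove nothing sharp when $np^2$ is a fixed power of $n$, which is the regime of the density models. There every edge lies on link cycles of bounded length, and we would not expect the same formulas to hold.

\medskip

Special groups with $\wp(\Gamma)<\Cdim(\partial\Gamma)$ can presumably also be made by a Rips construction with a Kazhdan kernel \cite{BO}, because $FL^q$ passes to quotients. What Corollary \ref{cor:main} shows is that the inequality is typical in a standard random model, with a gap that has a definite limit.

Every hyperbolic group acts properly on some $\ell^q$-space \cite{Yu}. We have shown only that our action has no fixed point. It seems likely that proper actions appear at the same threshold.

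\begin{conjecture}
Under the hypotheses of part (2) of Theorem \ref{thm:FL}, w.h.p.\ $\pi_1(X)$ has a proper affine isometric action on an $L^q$-space.
\end{conjecture}

A proof would require cocycles that cross the exceptional cells, which ours avoid.

\end{document}
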